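\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath,hyperref}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fol}{\operatorname{F\text{\o}l}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{notation}[defin]{Notation}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lem}[defin]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[defin]{Remark}

\begin{document}


\title[Isoperimetric profiles that depend on $p$]{Torsion-free solvable groups whose isoperimetric profiles depend on $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct finitely generated torsion-free solvable groups whose $\ell^p$-isoperimetric profiles, for $1\le p\le 2$, are pairwise inequivalent. This disproves the conjecture that Cheeger's inequality between the $\ell^1$ and $\ell^2$ profiles is sharp on every group. At all large scales the gap is the largest possible, up to logarithmic factors. As a consequence, the F\o lner function of a group does not determine the decay of its return probability.
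\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an infinite finitely generated (fg) group, with a finite generating set $S$. For a function $f$ on $G$ we write $\rho(g)f(x)=f(xg)$ and $\|\nabla f\|_p=\max_{s\in S}\|\rho(s)f-f\|_p$. The \textbf{$\ell^p$-isoperimetric profile} of $G$ is the function
\[
j_{p,G}(v)=\sup\left\{\frac{\|f\|_p}{\|\nabla f\|_p}\ :\ 0<|\supp f|\le v\right\}.
\]
Two non-decreasing functions are \textbf{equivalent}, written $j\simeq j'$, if there is $C$ such that $j(v)\le Cj'(Cv)$ and $j'(v)\le Cj(Cv)$ for all large $v$. The class of $j_{p,G}$ does not depend on $S$.

The values $p=1$ and $p=2$ have classical meanings. Up to constants, $j_{1,G}$ is the inverse of the \textbf{F\o lner function} $\Fol_G(r)$, the least size of a non-empty set $F$ with $|Fs\setminus F|\le |F|/r$ for all $s\in S$. The profile $j_{2,G}$ governs the \textbf{return probability} $\phi_G(T)=\mu^{*2T}(1)$, where $\mu$ is a symmetric probability measure whose support is finite, generates $G$ and contains the identity \cite{Cou96,CG97,BPS}. The two profiles are related by
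\begin{equation}\label{e-cheeger}
j_{1,G}^{1/2}\ \le\ j_{2,G}\ \le\ 2\,j_{1,G}.
\end{equation}
The right-hand inequality is Cheeger's inequality, and it is the usual way to bound the return probability by means of the F\o lner function. On general graphs and manifolds it is far from sharp (see for instance \cite{CL}). For groups the opposite has long been expected.

\begin{conj}
Every infinite fg group $G$ satisfies $j_{1,G}\simeq j_{2,G}$. More generally, the class of $j_{p,G}$ is the same for all $1\le p<\infty$.
\end{conj}

The problem comes from the work of Coulhon and of Pittet and Saloff-Coste on isoperimetry and random walks; see \cite{Cou00,PSC99}, and \cite{SCZ16,CD} for more recent discussions. We show that the conjecture is false, and that it is the \emph{left-hand} inequality in \eqref{e-cheeger} which can be almost an equality. We write $\exp^{[k]}$ and $\log^{[k]}$ for the $k$-fold iterates of $\exp$ and $\log$.

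\begin{thm}\label{thm-intro}
For every $\alpha>0$ there is a $4$-generated group $G=G_\alpha$ with the following properties:
\begin{enumerate}
\item $G$ is torsion-free, and solvable of derived length at most $8$;
\item there is $C$ such that for all $p\in[1,2]$ and all large $v$, writing $x=\log^{[4]}v$,
\[
\frac{x^{\alpha}}{C\log x}\ \le\ j_{p,G}(v)^p\ \le\ C\,x^{\alpha}(\log x)^2 .
\]
\end{enumerate}
In particular $j_{p,G}(v)=j_{1,G}(v)^{1/p+o(1)}$ as $v\to\infty$, and the profiles $j_{p,G}$, $p\in[1,2]$, are pairwise inequivalent.
\end{thm}

If the conjecture were true, F\o lner sets and random walks would carry the same asymptotic information. The next statement shows that they do not. Let $W=\Z\wr(\Z\wr(\Z\wr(\Z\wr\Z)))$.

\begin{cor}\label{cor-intro}
For $1<\alpha<2$, the torsion-free solvable groups $G_\alpha\times W$ all have F\o lner function equivalent to $\exp^{[4]}(r\log r)$. Their return probabilities satisfy
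\[
-\log\phi_{G_\alpha\times W}(T)=T\big/(\log^{[3]}T)^{\alpha+o(1)},
\]
so they decay at pairwise different rates.

In the other direction, $G_\alpha$ and $G_\alpha\times W$ have inequivalent F\o lner functions, although $\log\phi_{G_\alpha\times W}(T)/\log\phi_{G_\alpha}(T)\to1$ when the product carries a product measure.
\end{cor}

To our knowledge, $j_{1,G}\simeq j_{2,G}$ held in every case where both profiles had been determined, and no counterexample was known, solvable or not. The known cases include polycyclic groups and many other solvable groups of finite rank \cite{PSC99,Tes}, and iterated wreath products \cite{Ers03,Ers06,SCZ16}. The closest earlier work is that of Brieussel and Zheng \cite{BZ}. They realise a very large class of functions as isoperimetric profiles of groups, but for each of these groups the class of $j_p$ is the same for all $p\in[1,2]$.

\textbf{On the construction}. We follow the scheme used by Le Boudec and Matte Bon \cite{LBMB} to build torsion-free solvable groups with few subquotients. That scheme is a variation on the diagonal products of Brieussel \cite{Bri} and Brieussel--Zheng \cite{BZ}, whose ancestor is \cite{Neu}. The group sits in a product of wreath products. In the $n$-th factor, one generator carries two letters $a,b$ at different positions, so this factor looks abelian until the two letters are brought to the same position. From \cite{LBMB} we also take the idea of avoiding torsion by using infinite virtually abelian lamp groups instead of finite ones.

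In those papers the letters lie on a cycle or a line, and the scale at which they meet is their distance. Here they lie in a wreath product, and $b$ occupies $2^n$ positions, given by the Walsh functions in $\Z^{2^n}$. The new point is that the scale at which the letters meet then depends on $p$. There are sets with relative boundary about $2^{-n}$ that keep the letters apart. On the other hand, Parseval's identity forces them to meet as soon as the relative $\ell^2$-gradient is below about $2^{-n/2}$. These two facts are relatives of the ``tribes'' example of Ben-Or and Linial \cite{BL} and of Enflo's inequality \cite{Enf}. Once the letters meet, a counting argument in the manner of Erschler \cite{Ers03} shows that the support must be very large.

\section{Proofs}

\subsection{Profiles and return probability}

The two lemmas in this paragraph are standard, and we prove them in the form in which they will be used.

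\begin{lem}\label{lem-general}
Let $G,H$ be infinite fg groups.
\begin{enumerate}
\item\label{it-mono} For fixed $v$, the quantity $j_{p,G}(v)^p$ is non-decreasing in $p$.
\item\label{it-prod} If $G\times H$ is given the union of the two generating sets, then
\[
\min\big(j_{1,G}(\sqrt v),\,j_{1,H}(\sqrt v)\big)\le j_{1,G\times H}(v)\le j_{1,H}(v).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Replacing $f$ by $|f|$ does not increase the gradient, so we may consider non-negative functions only. If $p\le q$, then $|y^{p/q}-z^{p/q}|^q\le|y-z|^p$ for $y,z\ge0$. Hence $f'=f^{p/q}$ satisfies $\|f'\|_q^q=\|f\|_p^p$ and $\|\nabla f'\|_q^q\le\|\nabla f\|_p^p$, which gives \eqref{it-mono}. For \eqref{it-prod}, the lower bound is obtained from the functions $f(g)f'(h)$, and the upper bound by passing from $f$ to $h\mapsto\sum_g f(g,h)$.
\end{proof}

\begin{lem}[\cite{Cou96,CG97}]\label{lem-return}
There is $C$, depending on $G$, $S$ and $\mu$, such that for all $T\ge1$ and all $v$ with $j_{2,G}(v)\ge C$,
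\[
\frac1v\exp\Big(-\frac{CT}{j_{2,G}(v)^2}\Big)\ \le\ \phi_G(T)\ \le\ \max\Big(\frac4v,\ \exp\Big(-\frac{T}{Cj_{2,G}(v)^2}\Big)\Big).
\]
\end{lem}

\begin{proof}
Write $j=j_{2,G}(v)$, $\phi=\phi_G$ and $P=\sum_g\mu(g)\rho(g)$. The support of $\mu*\mu$ is finite and generates $G$, so there is $A$ with
\[
A^{-1}\|\nabla f\|_2^2\le\|f\|_2^2-\|Pf\|_2^2\le A\|\nabla f\|_2^2\qquad\text{for all }f\in \ell^2(G).
\]
Choose $f\ge0$ with $\|f\|_2=1$, $|\supp f|\le v$ and $\|\nabla f\|_2\le2/j$. If $j^2\ge 8A$, Jensen's inequality gives
\[
e^{-8AT/j^2}\le\langle P^2f,f\rangle^T\le\langle P^{2T}f,f\rangle\le\phi(T)\|f\|_1^2\le\phi(T)v .
\]
For the upper bound, suppose that $\phi(T)\ge4/v$, and let $i<T$. Then $\|\mu^{*i}\|_2^2=\phi(i)\ge4/v$. The function $f=(\mu^{*i}-\phi(i)/4)_+$ has support of size at most $v$, and satisfies $\|f\|_2^2\ge\phi(i)/2$ and $\|\nabla f\|_2\le\|\nabla\mu^{*i}\|_2$. Hence $\phi(i)-\phi(i+1)\ge\phi(i)/(2Aj^2)$, and so $\phi(T)\le e^{-T/(2Aj^2)}$.
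\end{proof}

\subsection{Notation}

We write $C_m$ for the cyclic group of order $m$. If $H$ acts on a set $X$ and $A$ is a group, $A^{(X)}$ is the group of finitely supported functions $X\to A$. The group $H$ acts on it by $(h\cdot\varphi)(x)=\varphi(h^{-1}x)$, and $A\wr H=A^{(H)}\rtimes H$. All cosets are left cosets.

\subsection{The lamp groups}

Let $R\ge1$ be an integer and let $(m_1,m_2,m_3,m_4)=(2,3,5,7)$. We define finite groups $P_0\le P_1\le\dots\le P_4$ and elements $b_i\in P_i$. Let $P_0=\langle a\rangle\simeq C_R$ and $b_0=1$. For $1\le i\le4$ set
\[
X_i=P_{i-1}/\langle b_{i-1}\rangle,\qquad P_i=C_{m_i}^{(X_i)}\rtimes P_{i-1},\qquad b_i=z_ib_{i-1},
\]
where $z_i$ is the Dirac function at the trivial coset. The elements $z_i$ and $b_{i-1}$ commute and have coprime orders. By induction, $\langle b_i\rangle=\langle z_i\rangle\times\langle b_{i-1}\rangle$ has order $m_1\cdots m_i$, and $P_i=\langle a,b_i\rangle$. We write $P_i(R)$ when $R$ needs to be specified.

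We have $|P_i|=m_i^{|P_{i-1}|/(m_1\cdots m_{i-1})}|P_{i-1}|$, which is at most $\exp|P_{i-1}|$ when $R$ is large. Hence
\begin{equation}\label{e-size}
|P_3(R)|\le\exp^{[3]}(R)\qquad\text{for all large }R.
\end{equation}

\begin{defin}
Let $\mathbb F$ be the free group on $a,b$, and let $M$ be the kernel of the epimorphism $\mathbb F\to P_3(R)$ given by $a\mapsto a$, $b\mapsto b_3$. We set $\Gamma(R)=\mathbb F/[M,M]$.
\end{defin}

The group $\Gamma(R)$ is virtually abelian. It serves as a torsion-free substitute for $P_4(R)$.

\begin{lem}\label{lem-gamma}
The following hold:
\begin{enumerate}
\item\label{it-tf} $\Gamma(R)$ is torsion-free, and solvable of derived length at most $5$;
\item\label{it-onto} there is an epimorphism $\Gamma(R)\to P_4(R)$ with $a\mapsto a$ and $b\mapsto b_4$;
\item\label{it-growth} the ball of radius $\ell$ in $\Gamma(R)$ has at most $(2\ell+1)^{2|P_3(R)|}$ elements.
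\end{enumerate}
\end{lem}

\begin{proof}
The group $P_3$ has derived length at most $4$. Torsion-freeness is classical \cite{Hig}, and we recall the argument. The group $M/[M,M]$ is free abelian. If $g\in\mathbb F\setminus M$, then $E=\langle g,M\rangle$ is free and $[E,E]\le M$. So $g$ is non-trivial in the free abelian group $E/[E,E]$, which is a quotient of $E/[M,M]$. This proves \eqref{it-tf}.

The projection $P_4\to P_3$ has abelian kernel and sends $b_4$ to $b_3$, whence \eqref{it-onto}.

A word in $a,b$ defines a path in the Cayley graph of $P_3$. This graph has $2|P_3|$ edges, and its fundamental group is $M$. Suppose that two paths from the identity cross each edge the same algebraic number of times. Then they have the same endpoint and differ by a null-homologous loop, so they define the same element of $\Gamma(R)$. This gives \eqref{it-growth}.
\end{proof}

We next show that a measure on $P_4$ which is almost invariant under $\langle a\rangle$ and $\langle b_4\rangle$ has very large support. Say that a non-empty set $F\subseteq P_i$ is \textbf{thick} if $Fb_i=F$, and every coset of $\langle a\rangle$ that meets $F$ contains at least $R/1000$ points of $F$.

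\begin{lem}\label{lem-thick}
If $R$ is large, every thick subset of $P_4$ has at least $\exp^{[4]}(10^{-5}R)$ elements.
\end{lem}

\begin{proof}
We start with an observation. Let $Y$ be a non-empty finite set of functions on a set $X$. Suppose that for each $\varphi\in Y$ there are at least $D$ points $x\in X$ such that some element of $Y$ differs from $\varphi$ exactly at $x$. Then $|Y|\ge2^D$. Indeed, if $D>0$, choose $\varphi,\varphi'\in Y$ differing exactly at some $x$. The functions of $Y$ that agree at $x$ with $\varphi$, and those that agree at $x$ with $\varphi'$, form two disjoint sets satisfying the hypothesis for $D-1$. The observation follows by induction on $\lceil D\rceil$.

Let $\tau_0=R/1000$ and $\tau_i=2^{\tau_{i-1}/30}$. We claim that a thick set $F\subseteq P_i$ has at least $\tau_i$ elements. This is clear for $i=0$. Let $i\ge1$. For $\varphi\in C_{m_i}^{(X_i)}$ put $F_\varphi=\{\gamma\in P_{i-1}:\varphi\gamma\in F\}$, and let $Y=\{\varphi:F_\varphi\neq\emptyset\}$. The set $F$ is invariant under right multiplication by $b_{i-1}$ and by $z_i$. Thus for $\varphi\in Y$ the set $F_\varphi$ is thick in $P_{i-1}$. By induction it meets at least $\tau_{i-1}/30$ cosets of $\langle b_{i-1}\rangle$, as $b_{i-1}$ has order at most $30$. For $\gamma\in F_\varphi$ we have $\varphi\gamma z_i=\varphi'\gamma$, where $\varphi'\in Y$ differs from $\varphi$ exactly at $\gamma\langle b_{i-1}\rangle$. The observation gives $|F|\ge|Y|\ge\tau_i$.

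Finally $(\log2)/30000>10^{-5}$, so $\tau_4\ge\exp^{[4]}(10^{-5}R)$ for large $R$.
\end{proof}

\begin{prop}\label{prop-lamp}
Let $R$ be large, and let $\nu$ be a probability measure on $P_4(R)$ such that $\|\rho(\gamma)\nu-\nu\|_1\le10^{-6}$ for all $\gamma\in\langle a\rangle\cup\langle b_4\rangle$. Then $|\supp\nu|\ge\exp^{[4]}(10^{-5}R)$.
\end{prop}

\begin{proof}
Let $\eta=10^{-6}$, and recall that $b_4$ has order $210$. By the co-area formula, one of the non-empty level sets $F=\{\nu>\lambda\}$, $\lambda>0$, satisfies
\[
\frac1R\sum_{\gamma\in\langle a\rangle}|F\gamma\,\triangle\,F|+\sum_{\gamma\in\langle b_4\rangle}|F\gamma\,\triangle\,F|\le211\eta|F|.
\]
Let $F_0$ be the union of the cosets of $\langle b_4\rangle$ contained in $F$. Then $|F\setminus F_0|\le211\eta|F|$. Call a coset of $\langle a\rangle$ light if it contains at most $R/2$ points of $F$, and heavy otherwise. By the displayed inequality, the light cosets contain at most $422\eta|F|$ points of $F$ in total. There are at most $2|F|/R$ heavy cosets.

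Starting from $F_0$, we repeat the following step for as long as possible. Choose a coset of $\langle a\rangle$ that meets the current set in at least one and fewer than $R/1000$ points, and delete the $\langle b_4\rangle$-cosets of these points. No coset of $\langle a\rangle$ is chosen twice. So the number of points deleted is at most
\[
210\Big(422\eta|F|+\frac{2|F|}{R}\cdot\frac R{1000}\Big)<0.6\,|F|<|F_0|.
\]
What remains is a thick subset of $\supp\nu$, and Lemma \ref{lem-thick} applies.
\end{proof}

\subsection{The groups}

Let $Q=\Z\wr\Z$, generated by the shift $t$ and the lamp $u$ at $0$. Let $\overline Q=C_2\wr\Z$, and let $q\mapsto\overline q$ be reduction modulo $2$. The group $Q$ acts on $\overline Q$ by left translations, and we set
\[
V=\Z^{(\overline Q)},\qquad B=V\rtimes Q .
\]
We write $\delta_x\in V$ for the Dirac function at $x\in\overline Q$, and $e=\delta_1$. The group $B$ is generated by $t,u,e$. It is torsion-free and has derived length at most $3$. Its elements are written $(w,q)$, and for $w'\in V$ and $q'\in Q$ we have
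\begin{equation}\label{e-mult}
(w,q)\,w'=(w+q\cdot w',\,q),\qquad (w,q)\,q'=(w,\,qq').
\end{equation}

For an integer $j\ge0$ with binary expansion $\sum_i\epsilon_i2^i$, let $y_j=\prod_i t^iu^{\epsilon_i}t^{-i}\in Q$. If $j<2^m$, then $y_j$ has word length at most $3m$. For $n\ge1$ the set
\[
K_n=\{\overline{y_j}:0\le j<2^n\}
\]
is a subgroup of $\overline Q$ isomorphic to $C_2^n$, and $K_n\le K_{n+1}$. Let $D_n$ be the set of the $2^n$ homomorphisms $\chi\colon K_n\to\{\pm1\}$. Extending each $\chi$ by zero, we regard $D_n$ as a subset of $V$, and hence of $B$.

Now fix $\alpha>0$, and put $R_n=\lceil2^{n/\alpha}\rceil$ and $\Gamma_n=\Gamma(R_n)$. Define $\sigma_n\in\Gamma_n^{(B)}$ by
\[
\sigma_n(y_j)=a^j\quad(1\le j\le R_n),\qquad\sigma_n(\chi)=b\quad(\chi\in D_n),
\]
and $\sigma_n(g)=1$ for all other $g\in B$. Let $\Delta=\big(\prod_{n\ge1}\Gamma_n^{(B)}\big)\rtimes B$, where $B$ acts diagonally, and let $s=(\sigma_n)_{n\ge1}\in\Delta$.

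\begin{defin}
The group $G=G_\alpha$ is the subgroup of $\Delta$ generated by $S=\{t,u,e,s\}$.
\end{defin}

\begin{notation}
For $g\in B$ we put $s_g=gsg^{-1}$, and $N$ is the subgroup generated by all the $s_g$. Thus $G=N\rtimes B$. The $n$-th component of $\psi\in N$ is written $\psi_n$.
\end{notation}

The $n$-th component of $s_g$ has the letter $a^j$ at $gy_j$ and the letter $b$ at every point of $gD_n$.

\begin{lem}\label{lem-solvable}
The group $G$ is torsion-free, and solvable of derived length at most $8$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-gamma}, $N$ is torsion-free of derived length at most $5$. The quotient $B$ is torsion-free of derived length at most $3$.
\end{proof}

\subsection{Keeping the letters apart}

In this paragraph we construct F\o lner sets in $G$. Throughout, $n$ is large, and
\[
k=2^n=|K_n|,\qquad r=\lfloor k/(4n)\rfloor .
\]

\begin{lem}\label{lem-box}
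There is a non-empty set $\Omega\subseteq\Z^{K_n}$, of size at most $r^k$, such that:
\begin{enumerate}
\item no two elements of $\Omega$ differ by an element of $\pm D_n$;
\item $|(\Omega+\delta_x)\setminus\Omega|\le4|\Omega|/r$ for every $x\in K_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I=\{0,\dots,r-1\}^{K_n}$, and let $\Omega$ be the set of $w\in I$ such that $w+\chi\notin I$ for all $\chi\in\pm D_n$. The first property is clear. All the coordinates of a vector $\chi\in\pm D_n$ are equal to $\pm1$. So the proportion of $w\in I$ with $w+\chi\in I$ is $(1-1/r)^k\le e^{-4n}\le k^{-4}$. Therefore $|I\setminus\Omega|\le2k^{-3}|I|\le|I|/r$, and
\[
|(\Omega+\delta_x)\setminus\Omega|\le|(I+\delta_x)\setminus I|+|I\setminus\Omega|\le2|I|/r\le4|\Omega|/r.\qedhere
\]
\end{proof}

\begin{lem}\label{lem-base}
There is a non-empty set $\Phi\subseteq B$ such that:
\begin{enumerate}
\item\label{it-size} $|\Phi|\le\exp^{[2]}(k^2)$;
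\item\label{it-folner} $|\Phi g\setminus\Phi|\le4|\Phi|/r$ for $g\in\{t,u,e\}$;
\item\label{it-apart} $\Phi y_j\cap\Phi\chi=\emptyset$ for all $j\ge0$, all $m\ge n$ and all $\chi\in D_m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma\subseteq Q$ be the set of elements $\varphi t^i$, where $0\le i<r$ and $\varphi\in\Z^{(\Z)}$ has its support and its values in $\{0,\dots,r-1\}$. Then $|\Sigma|=r^{r+1}$ and $|\Sigma t\setminus\Sigma|=|\Sigma u\setminus\Sigma|=|\Sigma|/r$. Let $x_1K_n,\dots,x_lK_n$ be the distinct cosets of $K_n$ that meet the image of $\Sigma$ in $\overline Q$. For $w\in V$, define $w_i\in\Z^{K_n}$ by $w_i(x)=w(x_ix)$. Let $U$ be the set of $w\in V$ that are supported in the union of these cosets and satisfy $w_i\in\Omega$ for all $i$. Thus $U$ is a copy of $\Omega^l$. We set
\[
\Phi=\{(w,q):w\in U,\ q\in\Sigma\}.
\]
Since $l\le r^{r+1}$, we have $|\Phi|\le r^{kr^{r+1}}r^{r+1}$, which gives \eqref{it-size} for large $n$.

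By \eqref{e-mult}, multiplication by $t$ or $u$ changes only $q$. Multiplication by $e$ adds $\delta_{\overline q}$ to $w$, and so adds a Dirac function to exactly one of the $w_i$. Hence \eqref{it-folner} follows from the properties of $\Sigma$ and $\Omega$.

Suppose that $(w,q)y_j=(w',q')\chi$, with $(w,q),(w',q')\in\Phi$ and $\chi\in D_m$, $m\ge n$. By \eqref{e-mult} we have $w-w'=q'\cdot\chi$. Write $\overline{q'}=x_ix_0$ with $x_0\in K_n$. Then for all $x\in K_n$,
\[
w_i(x)-w'_i(x)=\chi(x_0^{-1}x)=\chi(x_0)\chi(x).
\]
The restriction of $\chi$ to $K_n$ belongs to $D_n$. So $w_i-w_i'\in\pm D_n$, contrary to Lemma \ref{lem-box}. This proves \eqref{it-apart}.
\end{proof}

\begin{prop}\label{prop-l1}
For all large $n$ we have $j_{1,G}\big(\exp^{[4]}(3R_n)\big)\ge2^n/(40n)$.
\end{prop}

\begin{proof}
Let $L\le N$ be the subgroup generated by the $s_g$, $g\in\Phi$. Let $L(\ell)$ be its ball of radius $\ell$ for these generators. We first bound $|L(\ell)|$.

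Let $m\ge n$. By Lemma \ref{lem-base}\eqref{it-apart}, at any given point of $B$ the $m$-th components of the generators of $L$ take their values either all in $\langle a\rangle$ or all in $\langle b\rangle$. Hence the projection of $L$ to $\prod_{m\ge n}\Gamma_m^{(B)}$ is abelian, and $L(\ell)$ has at most $(2\ell+1)^{|\Phi|}$ images there.

Let $m<n$. The $m$-th components of the elements of $L$ are supported in a fixed set of at most $|\Phi|(R_m+2^m)$ points. At each of these points, an element of $L(\ell)$ takes a value of length at most $R_n\ell$ in $\Gamma_m$. By Lemma \ref{lem-gamma}\eqref{it-growth}, we get $|L(\ell)|\le(2R_n\ell+1)^d$ for any $d$ such that
\[
d\ \ge\ |\Phi|\Big(1+2\sum_{m<n}(R_m+2^m)\,|P_3(R_m)|\Big).
\]
For large $n$ we have $k^2\le R_n^{2\alpha}\le e^{R_n}$, so $|\Phi|\le\exp^{[3]}(R_n)$. Together with \eqref{e-size}, this bounds the right-hand side by $(\exp^{[3]}(R_n))^3$. We may therefore take $d=\lfloor\exp^{[3]}(2R_n)\rfloor$.

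For large $n$ we then have
\[
|L(rd^2)|\le(2R_nrd^2+1)^d\le d^{4d}<2^{d^2}\le(1+1/r)^{rd^2}.
\]
So there is $\ell<rd^2$ with $|L(\ell+1)|\le(1+1/r)|L(\ell)|$. The set $E=L(\ell)$ satisfies $|E|\le2^{d^2}$, and $|Es_g\setminus E|\le|E|/r$ for all $g\in\Phi$.

Let $F=E\Phi\subseteq N\rtimes B$. Then $|F|=|E||\Phi|\le\exp(d^2)\le\exp^{[4]}(3R_n)$. For $\psi\in E$ and $g\in\Phi$ we have $(\psi g)s=(\psi s_g)g$, so $|Fs\setminus F|\le|F|/r$. For the other three generators we use Lemma \ref{lem-base}\eqref{it-folner}. Altogether $\|\nabla1_F\|_1\le8|F|/r$, and $r\ge2^n/(5n)$.
\end{proof}

\subsection{Forcing the letters to meet}

The F\o lner sets above are disjoint from their translates by the elements of $D_n$. We now show that a function with comparably small $\ell^2$-gradient is almost invariant under one of these elements. In fact a much weaker bound on the gradient suffices.

\begin{lem}\label{lem-parseval}
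For every $f\in\ell^2(G)$ and every $n\ge1$,
\[
2^{-n}\sum_{\chi\in D_n}\|\rho(\chi)f-f\|_2^2\ \le\ \frac{\pi^2}4\sum_{x\in K_n}\|\rho(\delta_x)f-f\|_2^2 .
\]
In particular there is $\chi\in D_n$ with $\|\rho(\chi)f-f\|_2\le11\,n\,2^{n/2}\|\nabla f\|_2$.
\end{lem}

\begin{proof}
The operators $\rho(\delta_x)$, $x\in K_n$, are commuting unitaries. By the spectral theorem, it is enough to prove the inequality when each $\rho(\delta_x)$ is a scalar $\exp(2\pi i\theta_x)$, with $|\theta_x|\le1/2$. Then $\rho(\chi)=\exp(2\pi i\sum_x\chi(x)\theta_x)$. By orthogonality of characters,
\[
2^{-n}\sum_\chi|\rho(\chi)-1|^2\le4\pi^2\,2^{-n}\sum_\chi\Big(\sum_x\chi(x)\theta_x\Big)^2=4\pi^2\sum_x\theta_x^2 .
\]
Since $|\rho(\delta_x)-1|=2|\sin\pi\theta_x|\ge4|\theta_x|$, the inequality follows.

If $x=\overline{y_j}\in K_n$, then $\delta_x=y_j\,e\,y_j^{-1}$ has word length at most $7n$. So $\|\rho(\delta_x)f-f\|_2\le7n\|\nabla f\|_2$. The last assertion follows, as $7\pi/2<11$.
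\end{proof}

\begin{prop}\label{prop-l2}
For all large $n$ and all $v<\exp^{[4]}(10^{-5}R_n)$, we have $j_{2,G}(v)\le10^{10}\,n\,2^{n/2}$.
\end{prop}

\begin{proof}
Let $f$ be finitely supported, with $\|f\|_2=1$ and $\eps:=\|\nabla f\|_2\le10^{-10}n^{-1}2^{-n/2}$. We must show that $|\supp f|\ge\exp^{[4]}(10^{-5}R_n)$.

We define a map $\kappa\colon G\to P_4(R_n)$, which reads the $n$-th lamp at the current position. For $\psi\in N$ and $g\in B$, let $\kappa(\psi g)$ be the image of $\psi_n(g)\in\Gamma_n$ under the epimorphism of Lemma \ref{lem-gamma}\eqref{it-onto}. For $\psi'\in N$ we have $\psi g\psi'=\psi\,(g\psi'g^{-1})\,g$, and $(g\psi'g^{-1})_n(g)=\psi'_n(1)$. Therefore
\begin{equation}\label{e-equiv}
\kappa(h\psi')=\kappa(h)\kappa(\psi')\qquad\text{for all }h\in G,\ \psi'\in N .
\end{equation}
Let $\nu$ be the push-forward under $\kappa$ of the probability measure $|f|^2$. By \eqref{e-equiv} and the Cauchy--Schwarz inequality, for all $\psi\in N$,
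\begin{equation}\label{e-push}
\|\rho(\kappa(\psi))\nu-\nu\|_1\le\big\|\rho(\psi)|f|^2-|f|^2\big\|_1\le2\|\rho(\psi)f-f\|_2 .
\end{equation}
Note that for $g\in B$, the element $\kappa(g^{-1}sg)$ is the image of $\sigma_n(g)$.

For $1\le j\le R_n$, the element $\psi=y_j^{-1}sy_j$ satisfies $\kappa(\psi)=a^j$. Its word length is at most $6\lceil\log_2(R_n+1)\rceil+1$, which is less than $n2^{n/2}$ for large $n$. Hence \eqref{e-push} gives $\|\rho(\gamma)\nu-\nu\|_1\le2\cdot10^{-10}$ for all $\gamma\in\langle a\rangle$.

Now let $\chi\in D_n$ be given by Lemma \ref{lem-parseval}, and let $\psi=\chi^{-1}s\chi$. Then $\kappa(\psi)=b_4$, and
\[
\|\rho(\psi)f-f\|_2\le(1+22\,n2^{n/2})\,\eps\le23\cdot10^{-10}.
\]
As $b_4$ has order $210$, we obtain $\|\rho(\gamma)\nu-\nu\|_1\le2\cdot210\cdot23\cdot10^{-10}<10^{-6}$ for all $\gamma\in\langle b_4\rangle$.

Proposition \ref{prop-lamp} now yields $|\supp f|\ge|\supp\nu|\ge\exp^{[4]}(10^{-5}R_n)$.
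\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm-intro}]
The first item is Lemma \ref{lem-solvable}. Let $v$ be large and $x=\log^{[4]}v$. In this proof $C$ denotes constants that depend only on $\alpha$.

Let $n$ be the largest integer with $3R_n\le x$. Then $2^n\ge x^\alpha/C$ and $n\le C\log x$. Proposition \ref{prop-l1} gives $j_{1,G}(v)\ge x^\alpha/(C\log x)$.

Let $n'$ be the smallest integer with $10^{-5}R_{n'}>x$. Then $2^{n'}\le Cx^\alpha$ and $n'\le C\log x$. Proposition \ref{prop-l2} gives $j_{2,G}(v)^2\le Cx^\alpha(\log x)^2$.

For $p\in[1,2]$ we have $j_{1,G}\le j_{p,G}^p\le j_{2,G}^2$ by Lemma \ref{lem-general}\eqref{it-mono}, and this proves the second item. In particular $j_{p,G}(v)=x^{\alpha/p+o(1)}$. The exponent $\alpha/p$ is an invariant of the equivalence class, so these profiles are pairwise inequivalent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-intro}]
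Erschler's computation of the F\o lner functions of iterated wreath products \cite{Ers03} gives $\Fol_W(r)\simeq\exp^{[4]}(r\log r)$. Equivalently, $j_{1,W}(v)\simeq\log^{[4]}v/\log^{[5]}v$. This class is unchanged when $v$ is replaced by $\sqrt v$. Since $\alpha>1$, Theorem \ref{thm-intro} and Lemma \ref{lem-general}\eqref{it-prod} show that $j_{1,G_\alpha\times W}\simeq j_{1,W}$. This is not equivalent to $j_{1,G_\alpha}(v)=(\log^{[4]}v)^{\alpha+o(1)}$. Both assertions about F\o lner functions follow.

We now apply Lemma \ref{lem-return} to $G_\alpha$, with $\log v=\sqrt T$ for the lower bound and $\log v=T$ for the upper bound. In both cases $\log^{[4]}v\sim\log^{[3]}T$, and we get
\[
-\log\phi_{G_\alpha}(T)=T\big/(\log^{[3]}T)^{\alpha+o(1)}.
\]

For $W$ we use the usual test functions. Let $r$ be a large integer. A tent function $f$ on $\Z$ with support of size $r$ satisfies $\|\nabla f\|_2\le5\|f\|_2/r$. Given a finitely supported function $f$ on a group $H$ satisfying this inequality, define $f'$ on $\Z\wr H$ as follows. Put $f'(\varphi,h)=f(h)$ if $\varphi$ is supported in $\supp f$ and has its values in $\{0,\dots,r^2-1\}$, and put $f'(\varphi,h)=0$ otherwise. Then $f'$ satisfies the same inequality for the standard generators, and $|\supp f'|=|\supp f|\,r^{2|\supp f|}$. After four steps the support has size $\exp^{[4]}(r^{1+o(1)})$. Hence $j_{2,W}(v)\ge(\log^{[4]}v)^{1-o(1)}$, and Lemma \ref{lem-return} gives
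\[
-\log\phi_W(T)\le T\big/(\log^{[3]}T)^{2-o(1)}.
\]

For a product measure we have $\phi_{G_\alpha\times W}=\phi_{G_\alpha}\phi_W$. Since $\alpha<2$, it follows that $\log\phi_{G_\alpha\times W}(T)/\log\phi_{G_\alpha}(T)\to1$, and this gives the stated formula. Finally, if $\phi$ and $\phi'$ are the return probabilities of two measures as in the introduction on the same group, then $\phi(CT)\le C\phi'(T)$ for some $C$ \cite{PSC00}. So the formula holds for every such measure.
\end{proof}

\begin{remark}
Theorem \ref{thm-intro} gives $j_{2,G}^2\le C\,j_{1,G}\,(\log j_{1,G})^3$ at all large scales. One logarithm comes from the union bound in Lemma \ref{lem-box}, and two come from the word length of the elements $\delta_x$ in Lemma \ref{lem-parseval}. We do not know whether an amenable group can satisfy $j_{2,G}^2\simeq j_{1,G}$ exactly.
\end{remark}

\subsection{Final comments}

Two questions are left open. The first concerns exponents $p>2$. We do not know whether $j_{p,G}\simeq j_{2,G}$ for every fg group $G$ and every $p>2$. Our upper bound on $j_{2,G}$ rests on the Hilbert space inequality of Lemma \ref{lem-parseval}, and gives no way to tell these profiles apart.

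The second concerns the size of the examples. The F\o lner function of $G_\alpha$ is $\exp^{[4]}(r^{1/\alpha+o(1)})$. Some iterated exponential seems inherent in the method, because the lamps are indexed by a F\o lner set of a group that is itself a wreath product. It would be interesting to know whether a group with F\o lner function $\exp(r^{\beta+o(1)})$ must have return probability $\exp(-T^{\beta/(\beta+2)+o(1)})$, as sharpness of Cheeger's inequality would predict.

\end{document}
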